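\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\K}{\mathbb K}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\kf}{\mathfrak k}
\newcommand{\tf}{\mathfrak t}
\newcommand{\s}{\mathfrak s}
\newcommand{\bo}{\mathfrak b}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\ot}{\otimes}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\hJ}{\mathrm{ht}_J}
\newcommand{\subs}[1]{\par\vspace{.5cm}\noindent{\bf #1}}
\newenvironment{stm}[1]{\par\medskip\noindent{\bf #1}\ \itshape}{\par\medskip}
\newcommand{\pf}{\noindent{\bf Proof:} }
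\newcommand{\epf}{$\blacksquare$}

\begin{document}

\title{The Harish-Chandra isomorphism for\\ quantum symmetric pair coideal subalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Kolb and Letzter proved that the center of a quantum symmetric pair coideal subalgebra is a polynomial ring. We strengthen this to a Harish-Chandra isomorphism for every symmetric pair. The center is identified with the invariants of a folded Weyl group, acting with signs, inside a commutative Cartan subquotient. We construct Verma modules and give a closed formula for their central characters.
\end{abstract}

\begin{center}{\Large Introduction}\end{center}

Let $\theta$ be an involution of a complex semisimple Lie algebra $\g$, with fixed subalgebra $\kf$. Letzter's theory of quantum symmetric pairs \cite{Let02} provides a coideal subalgebra $B$ of the simply connected quantized enveloping algebra $U$ of $\g$ which deforms $U(\kf)$. The generators of $B$ are adapted to the Iwasawa decomposition of $\g$, and a Cartan subalgebra of $\kf$ is usually not visible among them. For this reason the highest weight theory of $B$ has been developed one family at a time.

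The center $Z(B)$ is understood uniformly as an abstract algebra. Kolb and Letzter \cite{KL08} proved that it is a polynomial ring in $\mathrm{rank}(\kf)$ variables, and pointed out that no Harish-Chandra homomorphism was at their disposal. Kolb \cite{Kol20} used the universal $K$-matrix to give a basis of $Z(B)$ whose structure constants come from tensor products of $U$-modules. Song and Zhang \cite{SZ26} determined the center at odd roots of unity, and again recorded the absence of a Harish-Chandra isomorphism. These results do not give the scalar by which a central element acts on a module of given highest weight.

More is known for particular families. Gavrilik and Iorgov \cite{GI99} gave the eigenvalues of Casimir elements in type AI. Highest weight theories for types AI, AII, quasi-split AIII and DII appear in \cite{Wen20}, \cite{Wat21}, \cite{KS}. Harish-Chandra homomorphisms were defined by Stroppel and Wang \cite{SW26} for a pair of type AIII inside $\mathfrak{gl}_4$, and by Wang \cite{Wan26} for quasi-split AIII. Hoshino and Watanabe \cite{HW26} treat all of type AIII, including central characters of Verma modules. For general pairs Letzter \cite{Let19} constructed a commutative subalgebra of $B$ specializing to a Cartan subalgebra, but no corresponding triangular decomposition is known in general.

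Here we treat all symmetric pairs. Let $\sigma$ be the diagram automorphism in the outer class of $\theta$. Let $P^\sigma$ and $W^\sigma$ be its fixed points in the weight lattice and the Weyl group of $\g$. They are the weight lattice and the Weyl group of a root system $\Psi$, and $W^\sigma$ contains the Weyl group $W_\kf$ of $\kf$. For $a\in\Psi$ put
\[
 \epsilon_a=1\ \text{ if } s_a\in W_\kf,\qquad \epsilon_a=-1\ \text{ otherwise.}
\]
The simple $B$-submodules $L(\lambda)$ of finite-dimensional $U$-modules are indexed by highest weights $\lambda$ for $\kf$. We view the group algebra $\K[P^\sigma]$ as a ring of functions of $\lambda$ through $e^\eta(\lambda)=q^{2(\eta,\lambda+\rho_\kf)}$.

We embed $B$ in an algebra $\cB=B\ot_\cT R$, graded by a totally ordered lattice. Here $\cT$ is a commutative subalgebra generated by some of the standard generators of $B$, and $R$ is an explicit localized Laurent polynomial ring. The Cartan subquotient and the Harish-Chandra projection are then defined in the usual way:
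\[
 \cH=\cB_0\Big/\sum_{\delta>0}\cB_{-\delta}\cB_\delta,\qquad \pi:B\to\cB_0\to\cH .
\]

\begin{stm}{Theorem:}
For every symmetric pair the following statements hold.
\begin{enumerate}
\item[(i)] The algebra $\cH$ is a commutative polynomial ring $R[y_1,\dots,y_k]$, of transcendence degree $\mathrm{rank}(\kf)$. Its action on the highest weight lines of the $L(\lambda)$ identifies it with a ring of functions of $\lambda$.
\item[(ii)] The projection $\pi$ maps $Z(B)$ isomorphically onto the algebra of invariants in $\K[P^\sigma]$ for the action of $W^\sigma$ given by
\[ s_a\circ e^\eta=\epsilon_a^{\langle\eta,a^\vee\rangle}e^{s_a\eta}. \]
\item[(iii)] Let $t$ be a character of $P^\sigma$ with $t(a)=\epsilon_a$ for all $a\in\Psi$. There is a basis $\{b_\mu\}$ of $Z(B)$, indexed by the dominant $\mu\in P^\sigma$, such that $b_\mu$ acts on $L(\lambda)$ by
\[ \chi_\mu\big(t\,q^{2(\lambda+\rho_\kf)}\big), \]
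where $\chi_\mu$ is the Weyl character for $\Psi$.
\item[(iv)] Every character $p$ of $\cH$ is the highest weight of a Verma module for $B$. This module has the classical weight multiplicities and central character $p\circ\pi$.
\end{enumerate}
\end{stm}

\noindent Thus central characters are governed by $W^\sigma$, where the classical theory has $W_\kf$. For the split pair of type $E_8$ the index of $W_\kf$ in $W^\sigma$ is $135$. We also obtain a product formula for the quantum dimension of $L(\lambda)$, and show that central characters separate these modules.

As in \cite{KL08}, $q$ is an indeterminate. We do not classify all finite-dimensional simple $B$-modules. For many types we show that each of them is a highest weight module. For the remaining types this is shown only outside an explicit set of singular eigenvalues. That set contains the eigenvalues occurring in the nonclassical modules of \cite{IK05}.

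The basis theorem of \cite{KL08} is an input to the proof, while the $K$-matrix is not used. The subalgebra $\cT$, and the idea of enlarging $B$ so that its generators split into weight components, follow Watanabe \cite{Wat21}. The use of a subquotient in place of a Cartan subalgebra is modeled on the theory of finite $W$-algebras \cite{BGK08}. It is also close to the approach of \cite{HW26}. The form of the answer in (iii) was suggested by the comparison with cyclotomic Knizhnik--Zamolodchikov equations in \cite{DNTY23}.

Section 1 fixes notation and constructs the modules $L(\lambda)$. In Section 2 we show that the quantum trace is a trace on $B$-linear maps. It follows that the eigenvalue of $b_\mu$ is a quotient of two exponential sums, each supported on one $W^\sigma$-orbit. Section 3 identifies these sums by means of their Newton polytopes.

In Section 4 we choose $\cT$ so that its classical limit contains a regular element of $\kf$, and we define $\cB$ and $\cH$. Section 5 determines $\cH$. Its generators are cut out of central elements by difference operators. The theorem is assembled in Section 6, and an appendix lists the notation.

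\section{Preliminaries}

\subs{1.1 The quantized enveloping algebra.}
Fix a Cartan subalgebra and a Borel subalgebra $\h\subset\bo$ of $\g$, with simple roots $\alpha_i$ and fundamental weights $\omega_i$, $i\in I$. The symbols $P$, $P^+$, $W$, $w_0$, $\rho$ and $\le$ have their usual meanings. Short roots satisfy $(\alpha,\alpha)=2$. Let $G$ be the simply connected group of $\g$.

The ground field $\K$ is the algebraic closure of $\C(q)$. We embed it in the field of Puiseux series in $\hbar$ by $q=e^\hbar$, which defines $q^r$ for $r\in\Q$. Put $q_i=q^{(\alpha_i,\alpha_i)/2}$. The algebra $U$ has generators $E_i,F_i$ and $K_\mu$, $\mu\in P$. With $K_i=K_{\alpha_i}$, its coproduct is
\[
 \Delta E_i=E_i\ot1+K_i\ot E_i,\quad \Delta F_i=F_i\ot K_i^{-1}+1\ot F_i,\quad \Delta K_\mu=K_\mu\ot K_\mu .
\]
We write $U=U^-U^0U^+$ and $\Delta u=u_{(1)}\ot u_{(2)}$, and denote the counit by $\varepsilon$. The antipode satisfies $S^2(u)=K_{-2\rho}uK_{2\rho}$.

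Unless stated otherwise, $U$-modules are finite dimensional with weights in $P$. They separate the elements of $U$. The simple one of highest weight $\nu$ is $V(\nu)$. The space $\Hom(V,V')$ is a $U$-module by $u\cdot f=u_{(1)}fS(u_{(2)})$. The quantum trace $\tr_q(f)=\tr(K_{-2\rho}f)$ is a $U$-linear form on $\End(V)$.

\subs{1.2 Quantum symmetric pairs.}
Assume that $\theta$ is maximally split with respect to $(\h,\bo)$, with Satake diagram $(X,\tau)$. It acts on $P$ by $\Theta=-w_X\tau$, where $w_X$ is the longest element attached to $X\subseteq I$. If $\mathfrak n_X^+$ is generated by the $e_j$, $j\in X$, then
\[ \g=\kf+\bo,\qquad \kf\cap\bo=\h^\theta\oplus\mathfrak n_X^+. \tag{1}\]
Following \cite{Kol14}, let $B$ be generated by the $K_\mu$ with $\mu\in P^\Theta$, by $E_j$ and $B_j:=F_j$ for $j\in X$, and by
\[ B_i=F_i+c_i\,T_{w_X}(E_{\tau i})K_i^{-1},\qquad i\in I\setminus X. \]
Here $T_{w_X}$ is Lusztig's automorphism, and $c_i\in\C^\times$ is the constant for which $B_i$ specializes to $f_i+\theta(f_i)$. One has $\Delta B\subseteq B\ot U$.

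If monomials $F_{\mathbf i}=F_{i_1}\cdots F_{i_m}$ form a basis of $U^-$, then the corresponding monomials $B_{\mathbf i}$ form a basis of $B$, on either side, over the subalgebra generated by the $E_j$, $j\in X$, and the $K_\mu$, $\mu\in P^\Theta$. See \cite[Section 7]{Let02} and \cite[Section 6]{Kol14}.

The antipode converts the left coideals and right modules of \cite{KL08} into the present conventions. The algebras considered there depend on parameters. Over $\K$ they are all isomorphic, by maps which rescale the generators \cite[Section 2.5]{Wat21}. The rescaling of the $K_\mu$ extends from the root lattice to $P^\Theta$ because $\K^\times$ is divisible. Our main theorem therefore holds for all parameters, the modules $L(\lambda)$ being transported along these isomorphisms.

\subs{1.3 The folded root system.}
Put $\tau_0=-w_0$ and $\sigma=\tau\tau_0$. Choose a Cartan subalgebra $\tf$ of $\kf$. Its centralizer $\h'$ is a Cartan subalgebra of $\g$. Choose a $\theta$-stable Borel subalgebra $\bo'\supset\h'$, and identify $(\h',\bo')$ with $(\h,\bo)$ by an inner automorphism. Then $\theta|_{\h'}$ becomes $\sigma$, and $\tf^*$ becomes $(\h^*)^\sigma$. A particular choice of $\tf$ and $\bo'$ will be made in Section 4.2.

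The weight lattice $\Lambda$ of the connected reductive group $G^\theta$ is the orthogonal projection of $P$ to $(\h^*)^\sigma$. Let $\Lambda^+$ be the set of dominant weights and $\rho_\kf$ the half sum of positive roots for $\bo'\cap\kf$.

We recall some facts from \cite{Ste68}. The centralizer $W^\sigma$ acts faithfully on $(\h^*)^\sigma$ as a reflection group, and contains $W_\kf$. Its simple reflections are the longest elements $s_O$ attached to the $\sigma$-orbits $O\subseteq I$. The weights $\varpi_O=\sum_{i\in O}\omega_i$ form a basis of $P^\sigma$. The vectors $\varpi_O-s_O\varpi_O$ are the simple roots of a reduced root system $\Psi$, with Weyl group $W^\sigma$ and fundamental weights $\varpi_O$. Its Weyl vector is $\rho$, and its set of dominant weights is $P^\sigma_+=P^\sigma\cap P^+$.

For $\mu\in P_+^\sigma$ set
\[ A_{\mu+\rho}=\sum_{w\in W^\sigma}\mathrm{sgn}(w)e^{w(\mu+\rho)},\qquad \chi_\mu=A_{\mu+\rho}/A_\rho, \]
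where sgn is the sign character of the reflection group $W^\sigma$. Let $\T=\Hom(P^\sigma,\K^\times)$. For $t\in\T$, let $f\mapsto f^t$ be the automorphism $e^\eta\mapsto t(\eta)e^\eta$ of $\K[P^\sigma]$. By linear independence of characters, the rule
\[ e^\eta(\lambda)=q^{2(\eta,\lambda+\rho_\kf)} \tag{2}\]
embeds $\K[P^\sigma]$ in the ring of functions on $\Lambda^+$.

\subs{1.4 The locally finite part and the center.}
Let $\ad(u)v=u_{(1)}vS(u_{(2)})$ and put $U(\mu)=\ad(U)K_{2w_0\mu}$. By \cite{JL94}, the locally finite part of $U$ is $\bigoplus_{\mu\in P^+}U(\mu)$, and
\[
 U(\mu)U(\nu)\subseteq\sum_{\eta\le\mu+\nu}U(\eta),\qquad
 U(\mu)\subseteq\sum_{\alpha\le\mu-w_0\mu}U^-_{-\alpha}U^0U^+ . \tag{3}
\]

\begin{stm}{Theorem 1.4 \cite[Theorems 8.3, 8.5 and the proof of 9.3]{KL08}}
The center $Z(B)$ has a basis $\{d_\mu\mid\mu\in P_+^\sigma\}$ with $d_\mu\in\sum_{\nu\le\mu}U(\nu)$. Each product $d_{\mu_1}\cdots d_{\mu_r}$ has a nonzero component in $U(\mu_1+\dots+\mu_r)$.
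\end{stm}

The index set is given in \cite{KL08} by the condition $\Theta\mu=\mu+w_0\mu-w_X\mu$. Since $\Theta$ fixes $\mu-\tau\mu$, this is equivalent to $\sigma\mu=\mu$.

\subs{1.5 Specialization.}
Let $\cA\subset\K$ consist of the series without negative powers of $\hbar$. It is a Henselian valuation ring with residue field $\C$. Call an element of $U$ integral if it lies in the $\cA$-algebra generated by the $E_i$, $F_i$, $K_\mu$ and $(K_\mu-1)/(q-1)$. Each $U$-module $V$ has an $\cA$-lattice stable under the integral elements. Its reduction $\overline V$ is the $G$-module with the same character.

Put $V^B=\{v\mid bv=\varepsilon(b)v\text{ for all }b\in B\}$. The quantum Cartan--Helgason theorem (\cite{Let03}, see also \cite[Section 1.7]{KL08}) states that $\dim V^B=\dim\overline V{}^{\kf}$. Hence the lattice vectors in $V^B$ reduce onto $\overline V{}^\kf$. The coideal property gives $\Hom(V,V')^B=\Hom_B(V,V')$, so every $\kf$-linear map $\overline V\to\overline{V'}$ lifts to a $B$-linear map.

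The next statement is easy over $\K$. Its more delicate analog over $\Q(q)$, and earlier work of Letzter on this question, are discussed in \cite{KM26}.

\begin{stm}{Proposition 1.5}
There are pairwise nonisomorphic simple $B$-modules $L(\lambda)$, $\lambda\in\Lambda^+$, reducing to the simple $G^\theta$-modules. Every $U$-module $V$, and every $L(\lambda)\ot V$, is a direct sum of these modules with the classical multiplicities.
\end{stm}

\pf The $B$-linear endomorphisms of $V$ preserving the lattice form a finite $\cA$-algebra with reduction $\End_\kf(\overline V)$. As $\cA$ is Henselian, a complete set of primitive orthogonal idempotents lifts. The resulting summands of $V$ have simple reductions, so they are simple.

A nonzero map between two such summands can be rescaled to have nonzero reduction. Conversely, an isomorphism of their reductions lifts. Hence the summands are classified by their reductions. Every simple $G^\theta$-module occurs in some $G$-module, so all $\lambda\in\Lambda^+$ arise. The same argument applies to $L(\lambda)\ot V$, which is a $B$-direct summand of a $U$-module. \epf

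\medskip
We write $z(\lambda)$ for the scalar by which $z\in Z(B)$ acts on $L(\lambda)$. This function of $\lambda$ determines $z$.

\section{Quantum traces}

In this section we find difference equations for the functions $z(\lambda)$. Their coefficients are the classical tensor product multiplicities, provided that $z(\lambda)$ is first multiplied by a quantum dimension. We begin by showing that this dimension is well defined.

\subs{2.1 The trace property.}
The element $K_{2\rho}$ does not normalize $B$ in general, so the following result is not formal.

\begin{stm}{Proposition 2.1}
If $f:V\to V'$ and $g:V'\to V$ are $B$-linear maps between $U$-modules, then $\tr_q(fg)=\tr_q(gf)$.
\end{stm}

\pf For a $U$-module $M$, let $M^\sharp$ be the space of linear forms $\xi$ with $\xi(S^{-1}(b)m)=\varepsilon(b)\xi(m)$ for $b\in B$. These are the $B$-invariants in a dual module. The pairing of $M^\sharp$ with $M^B$ is perfect, since its reduction is. So there is an endomorphism $c$ of $M^B$, natural in $M$, with
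\[ \xi(K_{2\rho}v)=\xi(cv)\qquad(v\in M^B,\ \xi\in M^\sharp). \]

Let $v\in M^B$, $w\in N^B$ and $\xi\in(M\ot N)^\sharp$. Then $v\ot w$ is $B$-invariant. The identities
\begin{align*}
 S^{-1}(b)\ot1&=\Delta(S^{-1}(b_{(2)}))\,(1\ot b_{(1)}),\\
 1\ot S^{-1}(b)&=\Delta(S^{-1}(b_{(1)}))\,(S^{-2}(b_{(2)})\ot1),
\end{align*}
together with $b_{(1)}\in B$ and $S^{-2}(b)K_{2\rho}=K_{2\rho}b$, show that $\xi(\,\cdot\ot w)\in M^\sharp$ and $\xi(K_{2\rho}v\ot\cdot\,)\in N^\sharp$. Therefore
\[ \xi(K_{2\rho}v\ot K_{2\rho}w)=\xi(K_{2\rho}v\ot cw)=\xi(cv\ot cw), \]
that is, $c(v\ot w)=cv\ot cw$.

We claim that $c$ is the identity. We may take $M$ simple and $M^B=\K v$, with $v$ a lattice vector of nonzero reduction $\bar v$. Then $c$ is a scalar in $\cA$ with reduction $1$. The group $G^\theta$ has finite index in its normalizer. By Luna's criterion \cite{Lun75}, the orbit of any vector fixed by such a reductive subgroup is closed. Thus some homogeneous $G$-invariant polynomial of degree $n>0$ is nonzero at $\bar v$. It lifts to a $U$-linear map $M^{\ot n}\to\K$ which is nonzero on $v^{\ot n}$. Naturality gives $c^n=1$, and hence $c=1$.

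Finally take $M=\Hom(V,V')$, $v=f$ and $\xi=\tr_q(\,\cdot\,g)$. The form $\xi$ lies in $M^\sharp$ by the above, because $f\ot g\mapsto\tr_q(fg)$ is $U$-linear. We have $\xi(K_{2\rho}\cdot f)=\tr(fK_{-2\rho}g)=\tr_q(gf)$, and this equals $\xi(f)$. \epf

\subs{2.2 Quantum dimensions.}
Let $e\in\End_B(V)$ be an idempotent with image isomorphic to $L(\lambda)$. By Proposition 2.1, the scalar $d(\lambda)=\tr_q(e)$ depends only on $\lambda$. It reduces to $\dim L(\lambda)$, so it is nonzero, and $d(0)=1$. Let $\lambda^*$ be the highest weight of the dual $G^\theta$-module.

\begin{stm}{Lemma 2.2}
One has $d(\lambda^*)=d(\lambda)$.
\end{stm}

\pf Choose Chevalley generators for $(\h',\bo')$ which $\theta$ permutes up to sign. The associated Chevalley involution commutes with $\theta$ and is $-1$ on $\tf$. Any two maximally split pairs $(\h,\bo)$ are conjugate under $G^\theta$. So after composing with an element of $G^\theta$ we obtain an automorphism $\omega$ which preserves $\kf$, $\h$ and $\bo$, and which twists each simple $G^\theta$-module into its dual.

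It has the form $e_i\mapsto a_ie_{\tau_0i}$, $f_i\mapsto a_i^{-1}f_{\tau_0i}$ with $a_i\in\C^\times$. The same formulas define a Hopf automorphism of $U$ fixing $K_{2\rho}$. For $i\notin X$, this automorphism maps $B_i$ to a multiple of an element of the same form as $B_{\tau_0i}$, with some complex constant in place of $c_{\tau_0i}$. Since $\omega(\kf)=\kf$, the constant is $c_{\tau_0i}$. Thus $B$ is preserved. Twisting $V$ by the automorphism leaves $\tr_q(e)$ unchanged and turns the image of $e$ into $L(\lambda^*)$. \epf

\subs{2.3 Partial traces of central elements.}
For a $U$-module $V$, consider the partial trace
\[ P_V=(\mathrm{id}\ot\tr_q|_{\End(V)})\circ\Delta:U\to U. \]
It preserves $B$, and it commutes with $\ad(U)$ because $\tr_q$ is $U$-linear. As $Z(B)$ is the space of $\ad(B)$-invariants in $B$, it preserves $Z(B)$. Evaluating on $K_{2w_0\mu}$, we see that $P_V$ acts on $U(\mu)$ by the scalar $\mathrm{ch}_V(q^{2(\mu+\rho)})$.

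These scalars separate the weights $\mu\in P^+$. Hence the $U(\mu)$-components of a central element are central. For $\mu=\sum n_O\varpi_O$, let $b_\mu$ be the $U(\mu)$-component of $\prod d_{\varpi_O}^{n_O}$. By Theorem 1.4 and (3), the $b_\mu$ form a basis of $Z(B)$, with $b_0=1$ and
\[ b_\mu b_\nu\in b_{\mu+\nu}+\sum_{\eta<\mu+\nu}\K b_\eta . \tag{4}\]

\begin{stm}{Proposition 2.3}
For $\mu\in P^\sigma_+$, the function $N_\mu(\lambda)=d(\lambda)b_\mu(\lambda)$ belongs to $\K[P^\sigma]$. It is anti-invariant under $W_\kf$, its exponents lie in $W^\sigma(\mu+\rho)$, and it is divisible by $N_0$.
\end{stm}

\pf Let $e$ be as in Section 2.2. Compute the quantum trace of $\Delta(b_\mu)(e\ot1_V)$, first by decomposing $L(\lambda)\ot V$ and then by taking the partial trace over $V$. With $x=q^{2(\mu+\rho)}$, this gives
\[ \sum_{\lambda'}[L(\lambda)\ot V:L(\lambda')]\,N_\mu(\lambda')=\mathrm{ch}_V(x)\,N_\mu(\lambda). \tag{5}\]
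Define a linear form $\ell$ on $\K[\Lambda]^{W_\kf}$ by sending the irreducible character of highest weight $\lambda$ to $N_\mu(\lambda)$. Extend it to $\K[\Lambda]$ by averaging over $W_\kf$. By (5) and Proposition 1.5, $\ell$ vanishes on the ideal generated by the restrictions of all $f-f(x)$, $f\in\K[P]^W$.

The point $x$ has trivial stabilizer in $W$. So in $\K[P]$ these elements generate the full ideal of the finite set $Wx$. A point $wx$ lies in the subtorus $\Hom(\Lambda,\K^\times)$ exactly when $\sigma$ fixes $w(\mu+\rho)$, that is, when $w\in W^\sigma$. Hence $\ell$ is a linear combination of evaluations at the points $wx$, $w\in W^\sigma$.

These points are regular for $G^\theta$. By Weyl's formula, the value at $wx$ of the character of highest weight $\lambda$ is
\[ \sum_{u\in W_\kf}\mathrm{sgn}(u)\,q^{2(uw(\mu+\rho),\,\lambda+\rho_\kf)} \]
times a factor independent of $\lambda$. This proves everything except divisibility.

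By linearity, $d(\lambda)z(\lambda)$ lies in $\K[P^\sigma]$ for all $z\in Z(B)$. Taking $z=b_\mu^n$ shows that $N_0(N_\mu/N_0)^n\in\K[P^\sigma]$ for all $n$. Unique factorization now gives $N_0\mid N_\mu$. \epf

\section{The eigenvalues of central elements}

We show that the properties just established force $N_\mu$ to be a translate of a Weyl numerator for $\Psi$.

\subs{3.1 Newton polytopes.}
Let $c_\mu(w)$ be the coefficient of $e^{w(\mu+\rho)}$ in $N_\mu$, and let $\Pi_\mu$ be the convex hull of the exponents of $N_\mu$. These exponents lie on a sphere, so each of them is a vertex.

Note that $\lambda^*+\rho_\kf=-u(\lambda+\rho_\kf)$, where $u$ is the longest element of $W_\kf$. Thus Lemma 2.2 and anti-invariance give
\[ N_0\mapsto\pm N_0\quad\text{under}\quad e^\eta\mapsto e^{-\eta}. \tag{6}\]

\begin{stm}{Proposition 3.1}
There exists $t\in\T$ such that $N_\mu\in\K^\times A_{\mu+\rho}^{\,t}$ for all $\mu\in P_+^\sigma$.
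\end{stm}

\pf Let $\Omega=\{w\in W^\sigma\mid c_0(w)\ne0\}$. This set is nonempty.

\medskip\noindent{\it Step 1: the vertices.}
Multiply (4) by $d(\lambda)^2$ and compare the terms whose exponents have the largest possible scalar product with $w\rho$. This yields
\[ c_\mu(w)c_\nu(w)=c_0(w)c_{\mu+\nu}(w). \tag{7}\]
Taking $\nu=\mu$, we get $c_\mu(w)=0$ for $w\notin\Omega$. Hence $\Pi_\mu$ has at most as many vertices as $\Pi_0$.

Since $N_0\mid N_\mu$, the polytope $\Pi_0$ is a Minkowski summand of $\Pi_\mu$, so the normal fan of $\Pi_\mu$ refines that of $\Pi_0$. The two fans therefore coincide. The vertex $w\rho$ corresponds to the vertex $w(\mu+\rho)$, as both maximize $(w\rho,\cdot)$. In particular $c_\mu(w)\neq0$ for $w\in\Omega$, and (7) gives $c_\mu(w)=c_0(w)t_w(\mu)$ for some $t_w\in\T$.

\medskip\noindent{\it Step 2: the factors of $N_0$.}
Let $x\in\T$ be a zero of $N_0$. It is a zero of every $N_\mu$, so
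\[ \sum_{w\in\Omega}c_0(w)\,x(w\rho)\cdot t_w(\mu)\,x(w\mu)=0\qquad\text{for all }\mu\in P_+^\sigma . \]
Two of the characters $\mu\mapsto t_w(\mu)x(w\mu)$ must then agree. For fixed $w\ne w'$, this confines $x$ to a coset of a subgroup of codimension $\mathrm{rank}(w-w')$. The codimension is one only if $w'w^{-1}$ is a reflection $s_a$, and in that case $w-w'$ has image in $\Q a$. The zero set of $N_0$ has pure codimension one. Hence, up to a monomial,
\[ N_0=\prod_{a\in\Psi^+}p_a,\qquad p_a\in\K[P^\sigma\cap\Q a]. \tag{8}\]

\medskip\noindent{\it Step 3: the edges.}
By (8), every edge of $\Pi_0$ is parallel to a root. Its endpoints have equal length, so they are $w\rho$ and $ws_a\rho$ for some $w\in\Omega$ and $a\in\Psi^+$. The corresponding edge of $\Pi_\mu$ joins $w(\mu+\rho)$ to $ws_a(\mu+\rho)$.

Up to monomials, the parts of $N_0$ and $N_\mu$ on these edges are binomials in $e^{-wa}$, of degrees $\langle\rho,a^\vee\rangle$ and $\langle\mu+\rho,a^\vee\rangle$. The first binomial divides the second, so the first degree divides the second. Thus $\langle\rho,a^\vee\rangle=\sum_O\langle\varpi_O,a^\vee\rangle$ divides each of its summands. This forces $a$ to be simple.

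By (6), $0\in\Pi_0$. Hence $-w\rho$ lies in the cone spanned by the edge directions $-wa$ at the vertex $w\rho$. Every simple root occurs in $\rho$ with positive coefficient, so every simple root $a$ gives an edge at $w\rho$. It follows that $\Omega=W^\sigma$.

Each root $a$ is now the direction of an edge, and $p_a$ agrees up to a monomial with the binomial on that edge. Therefore
\[ N_0\in\K^\times e^\rho\prod_{a\in\Psi^+}(1-\kappa_ae^{-a}),\qquad\kappa_a\in\K^\times . \]

\medskip\noindent{\it Step 4: the coefficients.}
After translating all $N_\mu$ by one element of $\T$, we may assume that $\kappa_a=1$ for simple $a$. Suppose that $a$ has minimal height among the positive roots with $\kappa_a\neq1$. Then the coefficients of $e^{\rho-a}$ in $e^\rho\prod(1-\kappa_be^{-b})$ and in $A_\rho$ differ by $1-\kappa_a$. But $\langle\rho,a^\vee\rangle>1$, so $\rho-a$ is shorter than $\rho$, and both coefficients vanish. This contradiction shows that all $\kappa_a$ equal $1$.

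The binomial of $N_\mu$ on an edge of direction $a$ is thus divisible by $1-e^{-a}$. So $c_\mu(ws_O)=-c_\mu(w)$ for all $w$ and $O$, as required. \epf

\subs{3.2 The character formula.}
It remains to determine $t$ on the roots.

\begin{stm}{Theorem 3.2}
One has $t(a)=\epsilon_a$ for all $a\in\Psi$. After rescaling each $b_\mu$,
\begin{align*}
 b_\mu(\lambda)&=\chi_\mu^{\,t}(\lambda)=\chi_\mu\big(t\,q^{2(\lambda+\rho_\kf)}\big), \tag{9}\\
 d(\lambda)&=\prod_{a\in\Psi^+}
 \frac{q^{(a,\lambda+\rho_\kf)}-\epsilon_aq^{-(a,\lambda+\rho_\kf)}}
      {q^{(a,\rho_\kf)}-\epsilon_aq^{-(a,\rho_\kf)}} . \tag{10}
\end{align*}
\end{stm}

\pf Formula (9) follows from Proposition 3.1. Applying (6) to the factors $1-t(a)^{-1}e^{-a}$ of $N_0$ gives $t(a)^2=1$. Since $N_0(0)=1$, formula (10) holds with $t(a)$ in place of $\epsilon_a$.

Given $a\in\Psi$, choose $w$ with $w\rho-s_aw\rho=a$. Then $c_0(w)=-t(a)c_0(s_aw)$. If $s_a\in W_\kf$, anti-invariance gives $t(a)=1$. Reducing the formula for $d(\lambda)$ at $q=1$, we find
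\[ \dim L(\lambda)=\prod_{a\in\Psi^+,\ t(a)=1}\frac{(a,\lambda+\rho_\kf)}{(a,\rho_\kf)} . \]
By Weyl's dimension formula, the degree of this polynomial is the number of reflections in $W_\kf$. So no other root satisfies $t(a)=1$. \epf

\medskip
From now on $b_\mu$ is normalized by (9). Changing $t$ by a character trivial on $\Z\Psi$ only rescales the $b_\mu$. The values of $t$ are roots of unity.

\subs{3.3 Separation of the modules $L(\lambda)$.}

\begin{stm}{Corollary 3.3}
The modules $L(\lambda)$, $\lambda\in\Lambda^+$, have pairwise distinct central characters.
\end{stm}

\pf By (9), equality of central characters means that
$w(tq^{2(\lambda+\rho_\kf)})=tq^{2(\lambda'+\rho_\kf)}$ for some $w\in W^\sigma$. Then $wt=t$ and $w(\lambda+\rho_\kf)=\lambda'+\rho_\kf$. As $P^\sigma$ is the full weight lattice of $\Psi$, the stabilizer of $t$ is generated by the $s_a$ with $t(a)=1$ \cite{Ste68}. Thus $w\in W_\kf$, and $\lambda=\lambda'$. \epf

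\section{A weight grading}

The standard generators of $B$ rarely contain a full Cartan subalgebra of $\kf$. We show that they always contain a commuting family whose classical span includes a regular element of $\kf$. This is enough to define highest weights.

\subs{4.1 A set of commuting generators.}
Call a root $\beta$ real if $\Theta\beta=-\beta$.

\begin{stm}{Lemma 4.1}
There is a subset $J\subseteq I$, such that the $\alpha_i$, $i\in J$, are real and mutually orthogonal, with the following properties.
\begin{enumerate}
\item[(i)] The positive real roots $\beta_1,\dots,\beta_k$ orthogonal to all $\alpha_i$, $i\in J$, are mutually orthogonal.
\item[(ii)] Some $\nu_0\in P^+$ lies in the span of the $\alpha_i$, $i\in J$, and the $\beta_j$, and satisfies $(\nu_0,\beta_j)>0$ for all $j$.
\end{enumerate}
\end{stm}

\pf We may assume that the pair is irreducible, and we use Bourbaki's notation. If $k=0$, take $\nu_0=0$. If the $\alpha_i$ and $\beta_j$ span the $(-1)$-eigenspace of $\Theta$, take $\nu_0=\rho-\Theta\rho$. These two remarks give (ii) in cases (a)--(d).

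(a) For $\theta=\mathrm{id}$, for the diagonal pairs, and in types AII, DII, EIV, there are no real roots. In types AIII, AIV, BII, CII, DIII, EIII, EVII, FII, the positive real roots form an orthogonal basis of the $(-1)$-eigenspace. Take $J=\emptyset$.

(b) In types EII, EVI, EIX, the real roots form a system $D_4$ spanning the $(-1)$-eigenspace. Take for $J$ one node whose simple root is real. The roots of $D_4$ orthogonal to a given root form a system $3A_1$.

(c) In types CI, EV, EVIII, FI, G, one has $\Theta=w_0=-1$. Split $I=I_+\sqcup I_-$ into two sets of mutually orthogonal nodes, and take $J=I_+$. Let $r_\pm$ be the product of the simple reflections in $I_\pm$. Then $-1$ is a power of the Coxeter element $r_+r_-$. So $-r_+$ is conjugate to $r_+$ or $r_-$ in the dihedral group they generate. Comparing $(-1)$-eigenspaces, the orthogonal complement of $\{\alpha_i\mid i\in J\}$ is $W$-conjugate to the span of the simple roots in $I_+$ or in $I_-$. Hence the $\beta_j$ form an orthogonal basis of it.

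(d) In type AI take all odd nodes. Then $k=0$.

(e) In type EI take $J=\{1,4,6\}$. Then $k=1$ and $\beta_1$ is the highest root. Take $\nu_0=\beta_1$.

(f) In types BI and DI, $\Theta$ negates $\varepsilon_1,\dots,\varepsilon_r$ and fixes the other $\varepsilon_i$. Take the simple roots $\varepsilon_{2j-1}-\varepsilon_{2j}$ with $2j\le r$. The $\beta_j$ are the roots $\varepsilon_{2j-1}+\varepsilon_{2j}$ with $2j\le r$, together with $\varepsilon_r$ if $r$ is odd and $\g$ has type $B$. Their sum is dominant and serves as $\nu_0$. \epf

\medskip
For $i\in J$ one has $B_i=F_i+c_iE_iK_i^{-1}$. Put $B_i'=(q_ic_i)^{-1/2}B_i$, so that $\Delta B'_i=B'_i\ot K_i^{-1}+1\ot B'_i$. The algebra
\[ \cT=\K[K_\mu,\ B_i'\mid\mu\in P^\Theta,\ i\in J] \]
is a commutative right coideal subalgebra contained in $B$. It is a polynomial ring in the $B_i'$ over the group algebra of $P^\Theta$.

\subs{4.2 The Cartan subalgebra of $\kf$.}
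Let $\s\subseteq\kf$ be spanned by $\h^\theta$ and the classical limits of the $B'_i$. Let $\mathbf c$ be a product of Cayley transforms, in the commuting $SL_2$-subgroups attached to $J$, which carries each $\alpha_i^\vee$ to the limit of $B_i'$. The centralizer of $\s$ in $\g$ is
\[ \mathfrak l=\mathbf c\Big(\h\oplus\bigoplus_j(\g_{\beta_j}\oplus\g_{-\beta_j})\Big), \]
and $\theta$ interchanges $\mathbf c\g_{\beta_j}$ and $\mathbf c\g_{-\beta_j}$. Let $u_j$ span the fixed line in their sum. By Lemma 4.1(i),
\[ \tf:=\mathfrak l\cap\kf=\s\oplus\C u_1\oplus\dots\oplus\C u_k \]
is abelian. So it is a Cartan subalgebra of $\kf$, and no root of $\kf$ vanishes on $\s$. After rescaling the $u_j$, further Cayley transforms inside $\mathfrak l$ carry $\mathbf c\beta_j^\vee$ to $u_j$.

Let $\Gamma=\{\lambda|_\s\mid\lambda\in\Lambda\}$. Choose $\xi\in\s$ on which the elements of $\Gamma$ take distinct real values, and whose coefficients on the limits of the $B_i'$ are positive. Order $\Gamma$ by evaluation at $\xi$. Let $\bo'$ be the Borel subalgebra defined by $\xi+r\sum u_j$ for small $r>0$.

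Composing all the Cayley transforms with the identification of Section 1.3 gives an element of $W$, which we write as $\eta\mapsto\hat\eta$. It maps the orthogonal sum
\[ \Q P^\Theta\oplus\bigoplus_{i\in J}\Q\alpha_i\oplus\bigoplus_j\Q\beta_j \tag{11}\]
onto $\Q P^\sigma$. Since $\mathfrak l$ is a standard Levi subalgebra for $\bo'$, the $\hat\beta_j$ are $\sigma$-fixed simple roots. In particular they belong to $\Psi$. The reflection in $\hat\beta_j$ fixes the $\kf$-regular element $\xi$, so it is not in $W_\kf$. By Theorem 3.2,
\[ t(\hat\beta_j)=-1. \tag{12}\]

\subs{4.3 Weight bimodules.}
Introduce variables $x_i$, $i\in J$, and set
\[ R=\K[K_\mu,\ x_i^{\pm1},\ (x_i^2+q_i^n)^{-1}\mid\mu\in P^\Theta,\ i\in J,\ n\in\Z]. \]
Embed $\cT$ in $R$ by $B_i'\mapsto[x_i]:=(x_i-x_i^{-1})/(q_i-q_i^{-1})$. Then $R$ is flat over $\cT$. Let $\F$ be its field of fractions. We regard the elements of $R$ as functions on $\Lambda$ by
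\[ K_\mu(\lambda)=q^{(\hat\mu,\lambda)},\qquad x_i(\lambda)=q^{(\hat\alpha_i,\lambda)} . \]
These functions factor through $\Gamma$. Each $\delta\in\Gamma$ defines an automorphism of $R$ by $r^\delta(\lambda)=r(\lambda+\delta)$.

A $(\cT,R)$-bimodule $M$ is a {\it weight bimodule} if it is the sum of the subspaces
\[ M_\delta=\{m\mid am=ma^\delta\text{ for all }a\in\cT\},\qquad\delta\in\Gamma. \]
For $\delta\ne\delta'$, some $a^\delta-a^{\delta'}$ is a unit of $R$, since $[q_i^mx_i]-[q_i^nx_i]$ is a unit for $m\ne n$. Hence the sum is direct, and subquotients of weight bimodules are weight bimodules. Let $U_J$ be generated by $U^0$ and the $E_i,F_i$ with $i\in J$.

\begin{stm}{Lemma 4.3}
Let $V$ be a finite-dimensional $U_J$-module with weights in $P$. If $M$ is a weight bimodule, so is $M\ot V$. The projective $R$-module $(R\ot V)_\delta$ has rank $\sum_{\hat\eta|_\s=\delta}\dim V_\eta$.
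\end{stm}

\pf Consider tensor products of one-dimensional modules and of the two-dimensional modules of highest weight $\omega_i$, $i\in J$. They span the Grothendieck group of $U_J$, and every simple module is a summand of one of them. So it suffices to treat these factors.

The one-dimensional case is clear. In a suitable weight basis of the two-dimensional module $V$, the element $B_i'$ acts on $R\ot V$ by
\[ \begin{pmatrix}q_i^{-1}[x_i]&1\\1&q_i[x_i]\end{pmatrix}, \tag{13}\]
and the other generators of $\cT$ act by scalars in $R$. The vectors $(1,x_i)$ and $(-x_i,1)$ are eigenvectors with eigenvalues $[q_ix_i]$ and $[q_i^{-1}x_i]$. They form a basis, because $1+x_i^2$ is a unit. On $M_\delta\ot V$ the same formulas hold after a shift by $\delta$. \epf

\medskip
Evaluating $R$ at $\lambda=0$, we see that $\cT$ acts diagonalizably on every $U$-module, with weights in $\Gamma$. The eigenvalues of the integral elements $B'_i$ and $(K_\mu-1)/(q-1)$ still separate the weights after reduction. So the weight projections preserve lattices and reduce to the projections onto $\s$-weight spaces.

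In particular, the largest weight of $L(\lambda)$ is $\lambda|_\s$, and it has multiplicity one because $\xi$ is regular in $\kf$. Let $v_\lambda$ be a lattice generator of this weight space.

\subs{4.4 The algebra $\cB$ and its Cartan subquotient.}

\begin{stm}{Lemma 4.4}
The bimodule $\cB=B\ot_\cT R$ is a weight bimodule.
\end{stm}

\pf By flatness, $\cB\subseteq U\ot_\cT R$. Let $M$ be the sum of the weight spaces of $U\ot_\cT R$. It contains $1\ot R$, so it suffices to show that $BM\subseteq M$.

Let $U_J$ act on $U$ by $a\triangleright u=a_{(2)}uS^{-1}(a_{(1)})$. If $Y$ is a finite-dimensional submodule, then $m\ot u\mapsto um$ is a bimodule map on $M\ot Y$. Lemma 4.3 gives $YM\subseteq M$.

Let $j\notin J$ and $i\in J$. Then $E_i\triangleright F_j=0$ and $F_i\triangleright(E_jK_j^{-1})=0$. By the Serre relations, $F_j$ and $E_jK_j^{-1}$ therefore generate finite-dimensional submodules. Finally, $B$ lies in the algebra generated by these elements and $\cT$. Indeed, $K_j\in\cT$ for $j\in X$, and $K_{\tau j}K_j^{-1}\in\cT$ for all $j$. \epf

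\medskip
Suppose that a $(B,R)$-bimodule $M$ is a weight bimodule. Then
\[ (b\ot r)\cdot m=b\,m\,r^\delta\qquad(m\in M_\delta) \]
is well defined on $\cB$, and $\cB_{\delta'}M_\delta\subseteq M_{\delta'+\delta}$. This applies in particular to $M=\cB$. For $u\in\cB_{\delta'}$, both $((b\ot r)u)m$ and $(b\ot r)(um)$ equal $b(um)r^{\delta'+\delta}$.

Thus $\cB$ is a $\Gamma$-graded associative algebra, and every such $M$ is a graded $\cB$-module. Examples are the $U$-modules and the $L(\lambda)$, with $R$ acting on the right by evaluation at $0$. The ring $R$ is central in $\cB_0$. If $J=\emptyset$, then $\cB=B$.

Define the universal Verma module and the Cartan subquotient by
\[ \cM=\cB\Big/\sum_{\delta>0}\cB\cB_\delta=\bigoplus_{\delta\le0}\cM_\delta,\qquad \cH=\cM_0 . \]
Then $\cH$ is an $R$-algebra and $\cM$ is a $(\cB,\cH)$-bimodule. Let $\pi_\delta:B\to\cM_\delta$ be the natural projection, and put $\pi=\pi_0$.

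Each $f\in\cH$ acts on $v_\lambda$ by a scalar $f(\lambda)$. This defines a homomorphism of $R$-algebras from $\cH$ to the functions on $\Lambda^+$. Since $Z(B)$ maps into $\cB_0$, the restriction of $\pi$ to $Z(B)$ is an algebra homomorphism, and
\[ \pi(z)(\lambda)=z(\lambda)\qquad(z\in Z(B)). \tag{14}\]

\section{The structure of the Cartan subquotient}

We first determine the size of $\cH$ over $\F$ by specialization. Translation operators then serve both to pass from $\F$ to $R$ and to produce generators.

\subs{5.1 Ordered monomials.}
Put $\hJ(\sum n_i\alpha_i)=\sum_{i\notin J}n_i$, and filter $B$ by
\[ B^n=B\cap\sum_{\hJ(\alpha)\le n}U^-_{-\alpha}U^0U^+ . \]
Each $B^n$ is a right coideal, and $\cT\subseteq B^0$. We obtain an algebra filtration $\cB^n=B^n\ot_\cT R$, with images $\cM_\delta^n=\pi_\delta(B^n)R$ and $\cH^n=\cM_0^n$. The algebra $B$ is also graded by $\h^\theta$-weights.

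The algebra $U^-$ is a free right module over $\K[F_i\mid i\in J]$. So the monomials $F_{\mathbf i}$ of Section 1.2 can be chosen as the products of a monomial basis of this module with the monomials in the $F_i$, $i\in J$. The corresponding $B_i$ commute with the $E_j$, $j\in X$. Moreover, in the triangular decomposition $B_{\mathbf i}$ differs from $F_{\mathbf i}\in U^-_{-\alpha}$ by terms in $U^-_{-\alpha'}U^0U^+$ with $\alpha'<\alpha$.

It follows that $B$ is a free right $\cT$-module with a basis adapted to the filtration. In particular $B\subseteq\cB$. The degrees and $\h^\theta$-weights of the basis elements are those of the commutative monomials in the following variables:
\[
\begin{array}{l}
 \text{one of degree $\hJ(\alpha)$ and weight $-\alpha$ for each positive root }\alpha\notin\{\alpha_i\mid i\in J\},\\
 \text{one of degree $0$ and weight $\alpha$ for each root $\alpha$ of }\mathfrak n^+_X .
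\end{array} \tag{15}
\]
Only finitely many of these monomials have a given degree and weight. Hence each $\cM^n_\delta$ is a finitely generated $R$-module.

Filter $\kf$ in the same way, by intersecting it with $\bo+\sum_{\hJ(\alpha)\le n}\g_{-\alpha}$. By (1), the degrees and $\h^\theta$-weights of $\kf/\s$ are also given by (15). Choose a basis of $\kf$ modulo $\s$ which consists of $\s$-weight vectors and is adapted to the filtration. We may take its elements of weight zero to be $u_1,\dots,u_k$. Since $\mathbf c$ preserves the grading by $\hJ$, the element $u_j$ has degree
\[ n_j:=\hJ(\beta_j)\ge1 . \]

Again by (1), an element $y$ of this basis, of degree $n$, is a combination of elements of $\kf\cap\bo$ and of iterated commutators of degree at most $n$ in the limits of the $B_i$. So it is the limit of an integral element of $B^n$. Let $\tilde y\in\cB^n$ be the component of that element having the same $\s$-weight as $y$. By Section 4.3, $\tilde y$ preserves lattices and reduces to $y$.

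We form ordered monomials in the $\tilde y$, with negative weights on the left and positive weights on the right. The degree of a monomial is the sum of the degrees of its factors.

\begin{stm}{Proposition 5.1}
The ordered monomials of weight $\delta$ and degree at most $n$, with no factor of positive weight, form an $\F$-basis of $\cM^n_\delta\ot_R\F$. No nontrivial right $R$-linear combination of them annihilates all $v_\lambda$.
\end{stm}

\pf We use the following normalization. Given finitely many elements of $R$, not all zero, clear their denominators and expand them as series in $\hbar$ whose coefficients are polynomial functions on $\s^*$. After multiplication by a common scalar, the series have no negative powers, and their constant terms in $S(\s)$ are not all zero.

Suppose there is a nontrivial relation over $R$ among all ordered monomials. Normalize its coefficients, let it act on $U$-modules, and reduce. We obtain an element of $U(\kf)$ which annihilates all $G$-modules, but which is nonzero by the Poincar\'e--Birkhoff--Witt theorem. This is impossible. So the ordered monomials are independent. By the count (15), those of degree at most $n$ form a basis of $\cB^n\ot_R\F$.

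Monomials with a factor of positive weight vanish in $\cM$, so the remaining ones span. Suppose that a nontrivial combination of these annihilates all $v_\lambda$. The same reduction gives a nonzero element of $U(\mathfrak n_\kf^-)\ot S(\tf)$ annihilating the highest weight vectors of all simple $G^\theta$-modules. This is impossible as well, because any finite set of Poincar\'e--Birkhoff--Witt monomials in $U(\mathfrak n^-_\kf)$ acts independently on the highest weight vector when $\lambda$ is far from the walls. \epf

\subs{5.2 Difference operators.}
For $\nu\in P^+$ and a function $f$ on $\Lambda^+$, put
\[ (D_\nu f)(\lambda)=\sum_{0\le l_j\le\langle\nu,\hat\beta_j^\vee\rangle}f\Big(\lambda+\nu-\sum_jl_j\hat\beta_j\Big). \]
Here $\nu$ is projected to $\Lambda$. The proof below shows that all the arguments are dominant. Put $\delta_\nu=\nu|_\s$. This is the largest weight of $R\ot V(\nu)$. Let $p_\nu$ be the projection onto its weight space, and define $\phi_\nu:U\to R$ by $\phi_\nu(a)=\tr(p_\nu a)$.

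\begin{stm}{Lemma 5.2}
For $b\in B$ and $r\in R$ one has, as functions on $\Lambda^+$,
\[ D_\nu(\pi(b)r)=\pi(b_{(1)})\,\phi_\nu(b_{(2)})\,r^{\delta_\nu}. \]
In particular, $D_\nu$ preserves the space of functions given by $\cH^n$.
\end{stm}

\pf We may assume that $r=1$. The projection onto the largest weight space of $L(\lambda)\ot V(\nu)$ is the tensor product of the projection onto $\K v_\lambda$ with $p_\nu(\lambda)$. So the trace of $b$, composed with this projection, is the right hand side at $\lambda$.

Classically, the largest $\s$-weight space of $V(\nu)$ is the simple $\mathfrak l$-module of highest weight $\nu$. Its weights are the $\nu-\sum l_j\hat\beta_j$ occurring above. Its tensor product with the reduction of $v_\lambda$ consists of highest weight vectors for $\kf$. By Proposition 1.5, the summands of $L(\lambda)\ot V(\nu)$ meeting the largest weight space are therefore the modules $L(\lambda+\nu-\sum l_j\hat\beta_j)$, each occurring once. Computing the trace on these summands gives the left hand side. \epf

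\subs{5.3 Projectivity over $R$.}
Let $P_0^+$ be the set of $\nu\in P^+$ orthogonal to all $\hat\beta_j$. Since the $\hat\beta_j$ are simple roots, $P_0^+$ spans their orthogonal complement.

\begin{stm}{Proposition 5.3}
\begin{enumerate}
\item[(i)] For $\nu\in P_0^+$ there is a $\K$-linear map $Q_\nu:\cM\to\cM$ with $Q_\nu(\cM_\delta^n)=\cM_\delta^n$ for all $\delta,n$, such that for $m\in\cM$, $r\in R$, $f\in\cH$,
\[ Q_\nu(mr)=Q_\nu(m)r^{\delta_\nu},\qquad Q_\nu(mf)=Q_\nu(m)Q_\nu(f), \]
and $(Q_\nu f)(\lambda)=f(\lambda+\nu)$.
\item[(ii)] Every finitely generated $R$-subquotient of $\cM$ on which all these $Q_\nu$ induce surjections is projective.
\item[(iii)] The map from $\cH$ to functions on $\Lambda^+$ is injective. In particular, $\cH$ is commutative.
\end{enumerate}
\end{stm}

\pf (i) The largest weight space of $R\ot V(\nu)$ has rank one. It is the largest weight space coming from one simple $U_J$-summand of $V(\nu)$. Realize this summand as the top component of a tensor product as in Lemma 4.3. By (13), the weight space is generated by a tensor product $v$ of vectors $(1,q_i^mx_i)$. Write $p_\nu=v\,v^*$. On this summand $v^*$ is the tensor product of the linear forms $(1,q_i^mx_i)/(1+q_i^{2m}x_i^2)$.

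For $\delta\in\Gamma$, let $v^{*\delta}$ be obtained by shifting the coefficients of $v^*$. Define $\phi^\delta:U\to R$ by $\phi^\delta(a)=v^{*\delta}(av)$. Then $\phi^\delta(K_\eta)$ is a nonzero scalar times a product of factors
\[ (q_i^l+q_i^{m}x_i^2)/(1+q_i^{m'}x_i^2),\qquad l,m,m'\in\Z, \]
so it is a unit of $R$. A linear map from a pointed coalgebra to an algebra is convolution invertible if it takes group-like elements to units \cite[Lemma 5.2.10]{Mon93}. Hence $\phi^\delta$ is convolution invertible.

The image of $v$ in $\cM_0\ot V(\nu)$ has weight $\delta_\nu$, and no larger weight occurs in $\cM\ot V(\nu)$. So there is a $\cB$-linear map $\iota:\cM\to\cM\ot V(\nu)$ with $\iota(1)=v$. For $m\in\cM_\delta$, define $Q_\nu(m)$ by taking the component of $\iota(m)$ in $\cM_\delta\ot V(\nu)$ and applying $v^{*\delta}$. The form $v^{*\delta}$ kills all weight spaces of $\cM_\delta\ot V(\nu)$ except the one of weight $\delta+\delta_\nu$. Therefore
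\[ Q_\nu(\pi_\delta(b)r)=\pi_\delta(b_{(1)})\,\phi^\delta(b_{(2)})\,r^{\delta_\nu}. \]

Since $B^n$ is a right coideal and $\phi^\delta$ is invertible, the map $b\ot r\mapsto b_{(1)}\ot\phi^\delta(b_{(2)})r^{\delta_\nu}$ is a bijection of $B^n\ot_\K R$. Thus $Q_\nu$ maps $\cM^n_\delta$ onto itself. For $\delta=0$, Lemma 5.2 gives $(Q_\nu f)(\lambda)=f(\lambda+\nu)$.

For $f\in\cH$, the $\cB$-linear maps $m\mapsto\iota(mf)$ and $m\mapsto\iota(m)(Q_\nu(f)\ot1)$ agree at $1$. Hence they are equal, which proves multiplicativity.

(ii) If elements $m_a$ generate such a module, then so do the $Q_\nu(m_a)$, and these satisfy the shifted relations. So every Fitting ideal of the module is stable under the shifts by $\delta_\nu$, $\nu\in P_0^+$. The monomials in the $K_\mu$ and $x_i$ are eigenvectors for these shifts, with pairwise distinct systems of eigenvalues. A nonzero stable ideal contains a nonzero Laurent polynomial, hence a monomial, and so equals $R$. Thus each Fitting ideal is $0$ or $R$, which implies projectivity.

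(iii) By (i) and (ii), each $\cH^n$ is torsion free over $R$. By Proposition 5.1, the kernel of the map is torsion. \epf

\subs{5.4 Generators of $\cH$.}
We now regard $\cH$ as a ring of functions on $\Lambda^+$. Put
\[ z_j(\lambda)=q^{(\hat\beta_j,\lambda+\rho_\kf)},\qquad y_j=\frac{z_j-z_j^{-1}}{q-q^{-1}} . \]
The $z_j$ are algebraically independent over $R$. Any element of $P^\sigma$ has the form $\hat\eta$, with $\eta\in P$ in the space (11). Orthogonal decomposition gives
\[ 2\eta=(\eta+\Theta\eta)+\sum_{i\in J}\langle\eta,\alpha_i^\vee\rangle\alpha_i+\sum_jm_j\beta_j,\qquad m_j=\langle\eta,\beta_j^\vee\rangle. \tag{16}\]
By (2), $e^{\hat\eta}$ is therefore $\prod z_j^{m_j}$ times a unit of $R$, and this unit is unchanged when $\eta$ is reflected in a $\beta_j$. In particular, $\K[P^\sigma]\subseteq R[z_1^{\pm1},\dots,z_k^{\pm1}]$.

\begin{stm}{Theorem 5.4}
One has $\cH=R[y_1,\dots,y_k]$, and $y_j\in\cH^{n_j}$.
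\end{stm}

\pf By Propositions 5.1 and 5.3, $\cH\ot_R\F$ is the polynomial ring $\F[\tilde u_1,\dots,\tilde u_k]$. Its filtration is by the weighted degree with $\deg\tilde u_j=n_j$. This degree is additive on products.

\medskip\noindent{\it Step 1: $y_j\in\cH$.}
Let $W_{\mathfrak l}\subseteq W^\sigma$ be generated by the reflections in the $\hat\beta_j$. Each $e^{\hat\eta}$ is a joint eigenfunction of the $D_\nu$. The eigenvalues for $\nu\in P_0^+$ determine the component of $\hat\eta$ orthogonal to the $\hat\beta_j$. The eigenvalue for the fundamental weight belonging to $\hat\beta_j$ then determines $|m_j|$. So two exponentials have the same eigenvalues exactly when their exponents are $W_{\mathfrak l}$-conjugate.

Let $\mu\in P_+^\sigma$ be $W^\sigma$-conjugate to $\hat\eta$, and suppose that $b_\mu\in B^n$. By (9) and (14), $\chi_\mu^{\,t}\in\cH^n$. By Lemma 5.2, its joint eigencomponents lie in $\cH^n$ as well. One of them is $\sum_{\zeta\in W_{\mathfrak l}\hat\eta}t(\zeta)e^\zeta$. If all $m_j\geq0$, then (12) and (16) show that
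\[ \prod_{j:\ m_j>0}\big(z_j^{m_j}+(-z_j^{-1})^{m_j}\big)\in\cH^n. \tag{17}\]
Taking for $\hat\eta$ the fundamental weight belonging to $\hat\beta_j$, we get $y_j\in\cH$.

\medskip\noindent{\it Step 2: $\deg y_j\ge n_j$.}
Write $y_jr=\sum_l\tilde u^{\,l}r_l$ with $r,r_l\in R$ and $r\neq0$, using only monomials of degree at most $\deg y_j$. Normalize $r$ and the $r_l$ together as in Proposition 5.1, and reduce. We obtain an identity of polynomial functions on $\tf^*$,
\[ (\hat\beta_j,\lambda+\rho_\kf)\,\bar r(\lambda)=\sum_lu^l(\lambda)\,\bar r_l(\lambda),\qquad \bar r,\bar r_l\in S(\s). \]
Here $\bar r\ne0$, since otherwise all $\bar r_l$ would vanish too. The function $(\hat\beta_j,\lambda)$ is a nonzero multiple of $\lambda(u_j)$. So the monomial $u_j$ occurs on the right, and $\deg y_j\ge n_j$.

\medskip\noindent{\it Step 3: $\deg y_j=n_j$.}
Apply (17) to the weight $\eta=\nu_0$ of Lemma 4.1. Then all $m_j$ are positive. The weight $\mu$ is dominant and $W$-conjugate to $\nu_0$, so $\mu=\nu_0$. The product of the reflections in the $\alpha_i$, $i\in J$, and the $\beta_j$ negates $\nu_0$, so $w_0\nu_0=-\nu_0$. By (3) and (16), we may therefore take
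\[ n=\hJ(2\nu_0)=\sum_jm_jn_j . \]
The $j$-th factor in (17) is a polynomial of degree $m_j$ in $y_j$. Hence $\sum m_j\deg y_j\le\sum m_jn_j$. Together with Step 2, this gives $\deg y_j=n_j$ for all $j$. The quotients $\cH^n/\cH^{n-1}$ are torsion free by Proposition 5.3, so $y_j\in\cH^{n_j}$.

\medskip\noindent{\it Step 4: generation.}
The monomials in the $y_j$ of degree at most $n$ are linearly independent, and they are as numerous as those in the $\tilde u_j$. So they form a basis of $\cH^n\ot_R\F$. Thus $\cH^n/(\cH^n\cap R[y_1,\dots,y_k])$ is a torsion module. The $Q_\nu$ fix the $y_j$, so they induce surjections of this quotient. By Proposition 5.3(ii) it is projective, and hence zero. \epf

\section{The Harish-Chandra isomorphism}

\subs{6.1 The image of the center.}
Parts (i) and (iii) of the theorem in the introduction follow from Proposition 5.3(iii) and Theorems 5.4 and 3.2. We now prove part (ii). Let $W^\sigma$ act on $\K[P^\sigma]$ by $w\circ f^t=(wf)^t$. Explicitly,
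\[ w\circ e^\eta=t(w\eta-\eta)\,e^{w\eta}. \]
By Theorem 3.2, this is the action described in the introduction.

\begin{stm}{Theorem 6.1}
The projection $\pi:B\to\cH$ restricts to an algebra isomorphism
\[ Z(B)\ \xrightarrow{\ \sim\ }\ \K[P^\sigma]^{(W^\sigma,\circ)},\qquad b_\mu\mapsto\chi_\mu^{\,t}. \]
\end{stm}

\pf By (9), (14) and Proposition 5.3(iii), we have $\pi(b_\mu)=\chi_\mu^{\,t}$. The $b_\mu$ form a basis of $Z(B)$, and the $\chi_\mu^{\,t}$ form a basis of the invariants. \epf

\subs{6.2 Verma modules.}
Let $p:\cH\to\K$ be a character. By Theorem 5.4, it amounts to a character of $P^\Theta$, nonzero values $p(x_i)$ with $p(x_i)^2\notin-q_i^{\Z}$, and arbitrary values $p(y_j)$. Define
\[ M(p)=\cM\ot_\cH\K_p . \]
Extend $p$ to $R[z_1^{\pm1},\dots,z_k^{\pm1}]$, and let $x_p\in\T$ be the restriction of the extension to $P^\sigma$. It is well defined up to the $\circ$-action of $W_{\mathfrak l}$.

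\begin{stm}{Theorem 6.2}
\begin{enumerate}
\item[(i)] One has $\dim M(p)_\delta=\dim U(\mathfrak n_\kf^-)_\delta$ for all $\delta\in\Gamma$. The $B$-module $M(p)$ has a unique simple quotient.
\item[(ii)] The element $b_\mu$ acts on $M(p)$ by $\chi_\mu(tx_p)$. The modules $M(p)$ and $M(p')$ have the same central character if and only if $tx_{p'}\in W^\sigma(tx_p)$. Each central character arises from only finitely many $p$.
\item[(iii)] Let $L$ be a finite-dimensional simple $B$-module on which no $B_i'$, $i\in J$, has an eigenvalue of the form
\[ \pm\sqrt{-1}\,\frac{q_i^{n/2}+q_i^{-n/2}}{q_i-q_i^{-1}},\qquad n\in\Z . \]
Then $L$ is the simple quotient of some $M(p)$. The condition is empty for the types in case (a) of Lemma 4.1.
\end{enumerate}
\end{stm}

\pf (i) Fix $\delta$, and set
\[ C^n=\cM_\delta^n\Big/\Big(\cM^{n-1}_\delta+\sum_j\cM_\delta^{n-n_j}y_j\Big). \]
This is a projective $R$-module by Proposition 5.3. By Proposition 5.1 and Theorem 5.4, its rank is the number of ordered monomials of weight $\delta$ and degree $n$ with all factors of negative weight. So $C=\bigoplus_nC^n$ has rank $\dim U(\mathfrak n^-_\kf)_\delta$.

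Splitting the projections $\cM^n_\delta\to C^n$ gives a map $C\ot_R\cH\to\cM_\delta$, which is surjective by induction on $n$. Its source is torsion free over the domain $\cH$, and by Proposition 5.1 both sides have the same rank. So it is bijective. Thus $\cM_\delta$ is projective over $\cH$ of the required rank, which gives the dimension formula.

The line $M(p)_0$ generates $M(p)$ over $B$, and $\cT$ acts on the spaces $M(p)_\delta$ by distinct characters. Hence the sum of all proper submodules is proper.

(ii) The element $b_\mu$ acts on the generating line by $p(\pi(b_\mu))=\chi_\mu(tx_p)$. The Weyl characters separate the $W^\sigma$-orbits in $\T$. By (11) and (16), the $e^\eta$ give a subgroup of finite index in the group of monomials in the $K_\mu$, $x_i$ and $z_j$. So each point of $\T$ comes from finitely many $p$.

(iii) Choose an eigenvector of $\cT$ in $L$. By hypothesis, its eigenvalue extends to a character of $R$. So $L$ is a quotient of $\cB\ot_R\K$, and is therefore a graded $\cB$-module. The commutative algebra $\cH$ acts on its largest weight space and has an eigenvector there, of eigenvalue $p$ say. This gives a nonzero map $M(p)\to L$. \epf

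\subs{6.3 Examples.}
If $\theta$ is inner, then $\Psi$ is the root system of $\g$, and $t$ is an element of $G$ inducing $\theta$. So $b_\mu$ acts on $L(\lambda)$ by the trace of $t\,q^{2(\lambda+\rho_\kf)}$ on the simple $\g$-module of highest weight $\mu$. For $\theta=\mathrm{id}$ this is the usual Harish-Chandra isomorphism for $U$. For $(\mathfrak{sl}_2,\mathfrak{so}_2)$ it says that the generator of $B$ has eigenvalues proportional to $q^n-q^{-n}$.

For $(\mathfrak{sl}_{2m},\mathfrak{so}_{2m})$, the system $\Psi$ has type $B_m$, and $\epsilon_a=-1$ exactly for the short roots. Write $\lambda+\rho_\kf=(l_1,\dots,l_m)$. The spin character gives a central element with eigenvalue $\prod_i(q^{l_i}-q^{-l_i})$, up to normalization. It deforms the Pfaffian; compare \cite{GI99}.

\section{Appendix: Index of notation}

\begin{tabbing}
Section 1.1:\quad\=$\cB$, $\cM$, $\cH$, $\pi$\qquad\=\kill
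Section 1.1:\>$\K$, $U$, $\tr_q$\>ground field, quantum group, quantum trace\\
Section 1.2:\>$\Theta$, $B$\>involution of $P$, coideal subalgebra\\
Section 1.3:\>$\Lambda$, $\rho_\kf$\>weight lattice and Weyl vector of $G^\theta$\\
\>$\Psi$, $\chi_\mu$, $\T$\>folded root system, its characters, its torus\\
Section 1.5:\>$L(\lambda)$\>simple $B$-submodules of $U$-modules\\
Section 2.2:\>$d(\lambda)$\>quantum dimension of $L(\lambda)$\\
Section 2.3:\>$b_\mu$, $N_\mu$\>basis of $Z(B)$, the function $d\cdot b_\mu$\\
Section 4.1:\>$J$, $\beta_j$, $\cT$\>chosen nodes, real roots, commutative coideal\\
Section 4.2:\>$\s$, $\Gamma$\>classical limit of $\cT$, its ordered weight lattice\\
Section 4.3:\>$R$, $\F$\>extension of $\cT$, its field of fractions\\
Section 4.4:\>$\cB$, $\cM$\>graded algebra, universal Verma module\\
\>$\cH$, $\pi$\>Cartan subquotient, projection onto it\\
Section 5.4:\>$y_j$\>generators of $\cH$ over $R$
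\end{tabbing}

\end{document}
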